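\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Rea}{{\rm Re\,}}

\begin{document}
\addtocounter{section}{-1}
\title[Fuchsian systems with prescribed exponents]
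{Fuchsian systems with prescribed monodromy and prescribed exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Hilbert's twenty-first problem asks which representations
$\rho:\pi_1(\P^1\setminus\Sigma)\to GL(n,\C)$ are the monodromy of a
Fuchsian system, that is, of a connection
$$
\nabla=d+\sum_{a\in\Sigma}A_a\frac{dz}{z-a}\ ,\qquad \sum_a A_a=0\ ,
$$
on the trivial bundle. By A.A. Bolibruch \cite{Bo1} and V.P. Kostov \cite{K},
all irreducible representations are. Bolibruch later weakened irreducibility
to the existence of a stable logarithmic connection of degree $0$ with
monodromy $\rho$ (\cite{Bo2}, see also \cite{Mk}). Here stability is tested on
$\nabla$-invariant subbundles only. H. Esnault and E. Viehweg \cite{EV} carried
the irreducible case over to higher genus, with semistable bundles in place of
trivial ones. Reducible counterexamples are due to Bolibruch \cite{AB} on
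$\P^1$, and to Esnault and C. Hertling \cite{EH} in every genus.

These existence theorems do not allow one to prescribe the exponents, that is,
the eigenvalues of the $A_a$. Their proofs change the exponents until the
bundle becomes trivial. Assume $n\geq2$ and $m=|\Sigma|\geq3$. The exponents
compatible with $\rho$ form a coset of a lattice of rank $N=mn-1$. Once the
local monodromies are put in triangular form (a \emph{marking}, see section 7),
every $\lambda$ in an $N$-dimensional cone of this coset defines a logarithmic
connection $(E_\lambda,\nabla)$ of degree $0$ with monodromy $\rho$ and
exponents $\lambda$. We call these $\lambda$ \emph{admissible}. If the local
monodromies are semisimple, the whole coset is admissible.

If $E_\lambda$ is trivial, the connection is semistable, which amounts to
finitely many explicit inequalities on $\lambda$, see (\ref{deg}). The converse
fails even for irreducible $\rho$. The obstruction is the vanishing of a tau
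function \cite{Ma}, a transcendental condition on $\rho$ and $\Sigma$. We prove
that, whatever $\rho$ and $\Sigma$ are, it almost never occurs.

\begin{thm}\label{mainthm}
Let $\rho$ be any marked representation. For all admissible $\lambda$ outside a
set of density zero, the bundle $E_\lambda$ is trivial if and only if the
connection $(E_\lambda,\nabla)$ is semistable.

In particular, if $\rho$ is irreducible, then for almost every admissible
$\lambda$ there is a Fuchsian system with monodromy $\rho$ and exponents
$\lambda$.
\end{thm}

Density zero means that a cube of side $\ell$ contains $o(\ell^N)$ exceptions.
The bound is uniform in the position of the cube, in $\rho$ and in the marking.
Moreover, the systems so obtained satisfy no algebraic relation.

\begin{thm}\label{dense}
The Fuchsian systems with monodromy $\rho$ are Zariski dense in the vector
space of all Fuchsian systems with poles in $\Sigma$ if and only if $\rho$ is
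the monodromy of a stable logarithmic connection of degree $0$. This holds for
every irreducible $\rho$.
\end{thm}

Both theorems follow from a statement about the Schlesinger transformations,
which shift the exponents by integers and preserve the monodromy. They act
birationally on the moduli space $M_0$ of stable logarithmic connections of
degree $0$ with ordered exponents. Call an irreducible subvariety
\emph{periodic} if it dominates the space of exponents and is invariant under a
subgroup of finite index.

\begin{thm}\label{periodic}
The only periodic subvariety of $M_0$ is the closure of the set of all stable
Fuchsian systems.
\end{thm}

To prove this we reduce a periodic subvariety $Z$ modulo $p$. The spectral
curve of the $p$-curvature is then invariant, and the $p$-th powers of the
Schlesinger transformations act as translations by its Jacobian. We study how
the sheets of these curves collide over $\Sigma$, and deduce from the
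Lang--N\'eron theorem that the translations generate a dense subgroup. A lower
bound for the number of moduli of the spectral curves, obtained over $\C$, then
forces $Z$ to be the whole space.

Several tools are borrowed. The spectral description of connections in
characteristic $p$ is that of Bezrukavnikov and Braverman \cite{BB}. That
discrete Painlev\'e equations acquire first integrals modulo $p$ is known, see
\cite{Ra} and \cite{JLR}. Lemma \ref{severi} is a variant of the dimension
count for Severi varieties \cite{Ha}. The passage from invariant subvarieties
to density zero follows Bell, Ghioca and Tucker \cite{BGT}, see also \cite{Pe}.

Unlike the Bolibruch--Kostov theorem, theorem \ref{mainthm} is special to
$\P^1$. Its analogue for semistable bundles fails in every positive genus
(see section 8).

\section{Schlesinger transformations}

The following conventions hold over any field.
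\begin{list}{}{}
\item[(1.A)] $X=\P^1$, $\Sigma\subset\A^1$ has $m\geq3$ points, $n\geq 2$ and
$N=mn-1$. A \emph{connection} is a bundle $E$ of rank $n$ with
$\nabla:E\to\omega_X(\Sigma)\otimes E$ and with an ordering
$\lambda_{a1},\dots,\lambda_{an}$ of the eigenvalues of each residue. If
$\deg E=d$, then $\lambda$ lies in the affine space
$\Lambda_d=\{\sum\lambda_{ai}=-d\}$. We write $M_d\to\Lambda_d$ for the
quasi-projective moduli space of stable connections of degree $d$. It is a
finite cover of the usual one \cite{La}.

\item[(1.B)] $\epsilon_{ai}$ is the standard basis of $\Z^{mn}$, and
$L\subset\Z^{mn}$ consists of the vectors with sum zero. A \emph{root at $a$}
is a vector $\alpha=\epsilon_{ai}-\epsilon_{aj}$, $i\neq j$. We put
$\lambda_\alpha=\lambda_{ai}-\lambda_{aj}$, and $s_\alpha\in W=S_n^m$ is the
corresponding transposition. A \emph{partial sum} is
$\lambda_I=\sum_a\sum_{i\in I_a}\lambda_{ai}$, where the $I_a$ are proper
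nonempty subsets of equal size. We call $\lambda$ \emph{regular} if all
$\lambda_\alpha$ and $\lambda_I$ are nonzero, and \emph{nonresonant} if none of
them lies in the image of $\Z$.
\end{list}

By the residue theorem, a connection with no partial sum in the image of $\Z$
is irreducible, hence stable.

Suppose $\lambda_{ai}$ is a simple eigenvalue. The kernel of the projection of
$E$ to its eigenline is a connection with exponents $\lambda+\epsilon_{ai}$.
Allowing a pole along the eigenline gives $\lambda-\epsilon_{ai}$, as in
Gabber's construction (\cite{EV}, section 1). For $\nu\in\Z^{mn}$ let $T_\nu$
be the composition of $|\nu|=\sum|\nu_{ai}|$ such steps which leads from
$\lambda$ to $\lambda+\nu$. It is an isomorphism between open subsets of the
moduli spaces. It is defined wherever no $\lambda_\alpha$ is an integer of
absolute value $\leq|\nu|$ and the result is stable.

If $\lambda$ is nonresonant, the completion of $E$ at $a$ is uniquely a sum of
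connections of rank one, and $T_\nu$ multiplies the $i$-th of them by
$(z-a)^{\nu_{ai}}$. So $W\ltimes L$ acts on the generic fibre of
$M_d\to\Lambda_d$, and the $T_\nu$ identify these generic fibres for the
various $d$.

\begin{Def}
An irreducible closed subvariety of $M_d$ is \emph{periodic} if it dominates
$\Lambda_d$ and its generic point has a finite orbit under $L$.
\end{Def}

We work in degree $1$, where semistability implies stability. Until section 6 we
fix a periodic subvariety $Z\subset M_1$ over $\C$ which is minimal for
inclusion. Its stabilizer in $L$ is denoted by $L'$ and its normalization by
$\tilde Z$. Its orbit under $W\ltimes L$ is finite.

\begin{lem}\label{walls}
There are a nonzero polynomial $G$ on $\Lambda_1$ and an integer $c_0>0$ with
the following properties.

{\rm (i)} Over $\{G\neq0\}$, $Z$ is disjoint from the other members of its
orbit under $W\ltimes L$, and every fibre of $Z\to\Lambda_1$ contains a point
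where this map is smooth.

{\rm (ii)} For every root $\alpha$ and $c\in\{c_0,c_0+1\}$, the subschemes
$\{\lambda_\alpha=c\}$ of $Z$ and of $\tilde Z$ are integral and dominate the
hyperplane $\lambda_\alpha=c$, and $G$ is not identically zero on them.
\end{lem}

\begin{proof}
Let $Z'\neq Z$ be in the orbit. The generic fibre of $Z\cap Z'$ is invariant
under a subgroup of finite index of $L$. Its components would be periodic and
smaller than $Z$, so it is empty. With generic smoothness this gives (i).

The algebraic closure of $\C(\lambda_\alpha)$ in $\C(Z)$ defines a connected
finite cover of $\A^1$. By means of $L'$, some nonzero translation of $\A^1$
lifts to it. The cover is therefore unramified, hence trivial. So almost all
fibres of $\lambda_\alpha$ on $Z$ and $\tilde Z$ are integral, and any large
$c_0$ will do.
\end{proof}

\section{The limit in the space of Higgs bundles}

Let $B$ be the space of pairs $b=(\Phi,\mu)$, where
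$\Phi=y^n+b_1y^{n-1}+\dots+b_n$ with $b_j\in H^0(X,\omega_X(\Sigma)^j)$, and
$\mu\in\Lambda_0$ is an ordering of the roots of $\Phi$ over $\Sigma$. The
equation $\Phi=0$ defines the spectral curve $C_b$ in the total space of
$\omega_X(\Sigma)$. Its arithmetic genus is $\gamma=1-n+(m-2)n(n-1)/2$, and $B$
is an affine bundle of rank $\gamma$ over $\Lambda_0$. We view $B$ inside the
vector space with coordinates $b_j$ of weight $j$ and $\mu$ of weight $1$.

Let $\bM$ be the moduli space of stable logarithmic $t$-connections of degree
$1$ with ordered exponents. It is quasi-projective over any noetherian base,
commutes with base change, and carries a universal family \'etale locally. The
group $\G_m$ scales $\nabla$, $\lambda$ and $t$. The fibre $t=1$ is $M_1$. The
fibre $\bM^0$ over $t=0$ parametrizes Higgs bundles, and the Hitchin map
$\chi:\bM^0\to B$ is proper. For all this see \cite{dCF}, section 2, and
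\cite{La}. Put
$$
\bZ=\overline{\G_m\cdot Z}\subset\bM\ ,\qquad \bZ^0=\bZ\cap\bM^0\ ,\qquad
Q=\chi(\bZ^0)\ ,
$$
and define $e,r$ by $\dim Z=N+e$ and $\dim Q=N+r$.

We use Langton's theorem in the following form (\cite{Si}, theorem 10.1): a
$t$-connection over $\C[[u]]$ with semistable generic fibre has a model over
$\C[[u]]$ with semistable special fibre. Applied to $u\nabla$, it shows that
$\bZ^0$ is not empty.

\begin{thm}\label{limit}
Every irreducible component of $Q$ dominates $\Lambda_0$, and $e\leq2r$.
\end{thm}

The first assertion reflects the fact that a Schlesinger transformation moves
the spectral curve only slightly when $t$ is small. For $\nu\in L'$, extend
$T_\nu$ equivariantly to a birational map of $\bZ$. It sends $(\lambda,t)$ to
$(\lambda+t\nu,t)$. Let $\sG\subset\bZ\times\bZ$ be the closure of its graph.
Cover $\bM$ by affine open sets, lift $\chi$ to regular vector-valued maps
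$\chi_j$ on them, and glue these by a partition of unity to a $C^\infty$
extension $\tilde\chi$ of $\chi$.

\begin{lem}\label{drift}
The first projection $\sG\to\bZ$ is proper. On every compact subset of $\sG$
one has $|\tilde\chi(x')-\tilde\chi(x)|\leq C|t|$ for some constant $C$.
\end{lem}

\begin{proof}
Let $x$ be a $\C[[u]]$-point of $\bZ$ whose generic point has $t\neq 0$ and
lies in the domain of $T_\nu$. Let $E$ be the corresponding family. The
transform of its generic fibre extends to a logarithmic $t$-connection over
$\C[[u]]$: take the reflexive extension which agrees with $E$ off $\Sigma$. By
Langton's theorem it has a stable model $E'$, which defines a $\C[[u]]$-point
$x'$ of $\bZ$. This proves properness.

At the generic point of the special fibre, $E$ and $E'$ have bases of the form
$(e_i)$ and $(u^{k_i}e_i)$. The two matrices of $\nabla_{\partial_z}$ in these
bases are conjugate. Modulo $t$, their characteristic polynomials are those of
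the Higgs bundles $E/tE$ and $E'/tE'$. The exponents also agree modulo $t$.
Hence $\chi_j(x)\equiv\chi_l(x')$ modulo $t$ whenever both sides are defined.
As this holds for all such arcs, $(\chi_j(x)-\chi_l(x'))/t$ has no polar
divisor on the normalization of $\sG$. So it is locally bounded.
\end{proof}

\begin{proof}[Proof of theorem \ref{limit}]
Let $q\in Q$ lie on exactly one component $Q_1$, and let $\nu\in L'$. Let
$\sK\subset\bZ$ be a compact neighbourhood of
$\{x\in\bZ^0:|\chi(x)-q|\leq1\}$, and let $C$ be the constant of lemma
\ref{drift} for the part of $\sG$ over $\sK$. If $(x,x')\in\sG$ with
$x\in\sK$, $|\tilde\chi(x)-q|\leq1$ and $|t|$ small enough, then $x'\in\sK$.
Indeed, any limit of such pairs for $t\to0$ has $\chi(x')=\chi(x)$, so its
second member is interior to $\sK$.

Choose $x_l\in\bZ$ tending to a point of $\bZ^0$ over $q$, with $t_l\neq0$ and
$\lambda(x_l)/t_l$ nonresonant. Fix $\delta>0$ with $C\delta<1$, and apply
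$T_\nu$ to $x_l$ exactly $\lfloor\delta/|t_l|\rfloor$ times. For large $l$ all
iterates stay in $\sK$. A limit of the last iterates gives $q'\in Q$ with
$$
|q'-q|\leq C\delta\ ,\qquad \mu(q')=\mu(q)+\tau\nu\ ,\qquad|\tau|=\delta\ .
$$
For small $\delta$ we have $q'\in Q_1$. So the Zariski closure of $\mu(Q_1)$
contains the line $\mu(q)+\C\nu$. Since $L'$ is Zariski dense in $\Lambda_0$,
the first assertion follows.

Now fix a basis vector $\epsilon=\epsilon_{ai}$, and let $Y$ be the fibre of
$\lambda+t\epsilon:\bZ\to\Lambda_0$ over a general point $v$. It has pure
dimension $e+1$, and $Y_0=Y\cap\{t=0\}$ has dimension $e$. So the cycles $Y_t$
converge for $t\to0$ to an effective cycle with support $Y_0$. The variety
$\chi(Y_0)$ has dimension $r$. Choose a linear map to $\C^r$ which is finite on
it, and let $\varphi$ be its composition with $\tilde\chi$. Then
$\varphi:Y_0\to\C^r$ is proper and surjective.

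Let $\Omega\geq 0$ be a nonzero form of top degree on $\C^r$ with compact
support. Let $U\subset \bM$ be a relatively compact open neighbourhood of
$Y_0\cap\varphi^{-1}({\rm supp}\,\Omega)$, and let $\kappa$ be a Fubini--Study
form on $\bM$. For small $t$, the closed form $\varphi^*\Omega$ has compact
support in $Y_t\cap U$, and
$$
\int_{Y_t\cap U}\varphi^*\Omega\wedge\kappa^{e-r}
$$
has a positive limit for $t\to0$. Hence the class of $\kappa^{e-r}$ in
$H^{2(e-r)}(Y_t,\R)$ is nonzero for small $t\neq0$.

But $Y_t$ is isomorphic to the fibre of $Z$ over $v/t-\epsilon$, and these
exponents are nonresonant for all but countably many $t$. For nonresonant
exponents, monodromy identifies the fibre of $M_1$ biholomorphically with an
affine character variety (\cite{Del}, see also \cite{In}). Thus $Y_t$ is a Stein
space of dimension $e$, and has no cohomology in degree $>e$ by \cite{Na}.
Therefore $2(e-r)\leq e$.
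\end{proof}

\section{Reduction modulo $p$}

If $\mu$ is regular, then $C_b$ is \'etale over $\Sigma$, with points $x_{ai}$
labelled by the $\mu_{ai}$. It is also integral, because the residue theorem on
a proper component would make a partial sum vanish. We need one more fact from
characteristic zero.

\begin{lem}\label{severi}
Fix $w_0\in X\setminus\Sigma$ and $g\geq 0$. The set of $b\in B$ such that
$\mu$ is regular, $C_b$ has geometric genus $g$, and $C_b$ has a singular point
over $w_0$, has dimension $<N+g$.
\end{lem}

\begin{proof}
Near a general point of a component of this set, the curves have a simultaneous
normalization $\tilde C_b$. Write the tautological form locally as $y\,dw$,
with $w$ a coordinate on $X$. A tangent vector to the family changes it, at
fixed $w$, by $\dot y\,dw-\dot w\,dy$, where the dots are derivatives in any
local trivialization of the family $\tilde C_b$. This variation is holomorphic
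apart from simple poles on $D=\sum x_{ai}$, and it determines the tangent
vector. So the tangent space embeds into $H^0(\omega_{\tilde C_b}(D))$, which
has dimension $N+g$.

The singular point gives either a point of $\tilde C_b$ where $dw=dy=0$, or two
points which keep the same image over $w_0$ throughout the family. In the first
case all variations vanish at that point. In the second, choose trivializations
in which the two points are constant. Then $\dot w=0$ at both, and $\dot y$
takes the same value at both, so the variations do not separate them. As
$\deg D\geq3$, the bundle $\omega_{\tilde C_b}(D)$ is very ample. In both cases
the embedding is thus not onto.
\end{proof}

Choose a finitely generated ring $R\subset\C$ over which all our data are
defined, and a map from $R$ to an uncountable algebraically closed field $k$ of
characteristic $p$. By localizing $R$ first, we arrange the following. The prime
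$p$ exceeds $c_0+1$, $\deg G$ and $[L:L']$. The formation of $\tilde Z$, $\bZ$
and $Q$ commutes with reduction, and $Z$ remains integral. The finitely
generated group $W\ltimes L$ permutes the reductions of the members of the orbit
of $Z$ as before. Finally, the conclusions of lemma \ref{walls}, theorem
\ref{limit} and lemma \ref{severi}, which are constructible, still hold. We now
work over $k$.

The characteristic polynomial of the $p$-curvature
$\psi=\nabla_{\partial_z}^p(dz)^p$ descends to the line $X'$ with coordinate
$w=z^p$. From now on $B$ and $C_b$ refer to $X'$, and $\Sigma$ is identified
with its image. The roots over $\Sigma$ are
$$
\mu_{ai}=\lambda_{ai}^p-\lambda_{ai}\ .
$$
The map $\lambda\mapsto\mu$ is an \'etale Galois cover $\Lambda_1\to\Lambda_0$
with group $L/pL$, and $\lambda$ is nonresonant exactly when $\mu$ is regular.
We obtain an $L$-invariant map $H:M_1\to B$. It extends to a \emph{proper} map
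$(H,t):\bM\to B\times\A^1$, with $H(s\cdot x)=s^p\cdot H(x)$ for $s\in\G_m$, and
on $\bM^0$ it is $\chi$ followed by Frobenius (\cite{La}, section 5;
\cite{dCF}, section 2).

Let $P$ be the normalization of $H(Z)$. Let $\bar P\supset P$ be the
normalization of the closure of $H(Z)$ in the weighted projective completion of
the ambient vector space. By properness, the image of $\bZ$ under $(H,t^p)$ is
the affine cone over this closure. So the cone over the boundary is the
Frobenius image of $Q$, and theorem \ref{limit} gives
\begin{equation}\label{boundary}
\begin{gathered}
\dim P=N+r\ ,\\
\text{no $\mu_\alpha$ vanishes on a component of $\bar P\setminus P$.}
\end{gathered}
\end{equation}

\begin{lem}\label{irred}
The zero set $D_\alpha$ of $\mu_\alpha$ on $P$ is irreducible. It is the image
of $\{\lambda_\alpha=c\}\subset\tilde Z$, both for $c=c_0$ and for $c=c_0+1$.
\end{lem}

\begin{proof}
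The image of $\tilde Z\to P\times_{\Lambda_0}\Lambda_1$ is closed, maps onto
$P$, and is invariant under $L'$. Since $L'$ maps onto $L/pL$, this image is the
whole fibre product. Now apply lemma \ref{walls} (ii).
\end{proof}

Let $E$ be a connection with nonresonant exponents $\lambda$ over an
algebraically closed extension of $k$, and let $b=H(E)$. Through $\psi$, $E$ is
a torsion free sheaf of rank $p$ on $C_b$, and $\sO_{C_b}$ commutes with $\sO_X$
and $\nabla$. For $\sN\in\Pic^0(C_b)$, the sheaf $E\otimes_{\sO_{C_b}}\sN$ is
thus a connection of the same degree, locally isomorphic to $E$.

\begin{lem}\label{jac}
{\rm (i)} $T_{p\nu}E=E\otimes\sO(-\sum\nu_{ai}x_{ai})$ for $\nu\in L$.

{\rm (ii)} If $E\otimes\sN\cong E$, then $\sN$ is trivial on the normalization
$\tilde C_b$.

{\rm (iii)} If $C_b$ is smooth, the fibre of $M_1$ over $(b,\lambda)$ is a
single orbit of $\Pic^0(C_b)$.
\end{lem}

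\begin{proof}
Take $a=0$ and put $\theta=\nabla_{z\partial_z}$. This operator is $w$-linear,
and $\psi=(\theta^p-\theta)\,dw/w$. The completion of $E$ at $x_{ai}$ is its
$i$-th formal summand. It has a generator $e_i$ with
$\theta e_i=\theta_i(w)e_i$, where $\theta_i(0)=\lambda_{ai}$ and
$\theta_i^p-\theta_i$ is the branch of $y$ at $x_{ai}$. As $w$ is a parameter of
$C_b$ at $x_{ai}$, we get (i). We also see that this completion is determined by
$(b,\lambda)$, and that its endomorphisms are the power series in $w$.

Off $\Sigma$, the crystalline differential operators form an Azumaya algebra of
rank $p^2$ on the cotangent bundle of $X'$ \cite{BB}. The sheaf $E$ splits it on
the smooth part of $C_b$. Hence the sheaf of horizontal endomorphisms of $E$
lies between $\sO_{C_b}$ and $\sO_{\tilde C_b}$. An isomorphism
$E\to E\otimes\sN$ thus gives a nonzero section of $\sN$ on $\tilde C_b$, which
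proves (ii). In (iii), let $E'$ be another point of the fibre. By what precedes,
the horizontal homomorphisms $E\to E'$ form a line bundle $\sN$ on $C_b$, and
$E\otimes\sN\to E'$ is an isomorphism. Comparing degrees gives $\deg\sN=0$.
\end{proof}

\section{Collisions of two exponents}

When a point $a\in\Sigma$ is fixed, we translate it to $0$, drop it from the
indices, and trivialize $\omega_{X'}(\Sigma)$ near it by $dw/w$. The roots of
$\Phi(w,y)$ are then power series
$$
y_i(w)=\mu_i+u_iw+\dots\ \in k(P)[[w]]\ .
$$

\begin{Def}
A root $\alpha=\epsilon_i-\epsilon_j$ at $a$ is \emph{simple} if
$\partial_w\Phi(0,\mu_i)$ is not identically zero on $D_\alpha$. It is
\emph{split} if all coefficients of $y_i$ and $y_j$ are regular along
$D_\alpha$.
\end{Def}

So $\alpha$ is simple when the spectral curve at the generic point of $D_\alpha$
is smooth over $a$. Equivalently, the specialization of $(y_i-y_j)^2$ to that
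point has a simple zero at $w=0$.

\begin{thm}\label{collide}
{\rm (i)} If $\alpha$ is simple, then $Z$ is invariant under $s_\alpha$ and
$T_\alpha$.

{\rm (ii)} If $\nu_\alpha=1$ for some $\nu\in L'$, then $\alpha$ is simple or
split.

{\rm (iii)} There exists a simple root.
\end{thm}

The first two parts rest on a computation with lattices. Let
$\alpha=\epsilon_1-\epsilon_2$ and $c\in\{c_0,c_0+1\}$. We refer to
$Z\cap\{\lambda_\alpha=c\}$ as the \emph{wall}. Let $O$ be the completed strict
henselization of $Z$ at the generic point of the wall. It is a discrete
valuation ring with uniformizer $\varpi=\lambda_\alpha-c$, and by lemma
\ref{irred} it dominates the local ring of $D_\alpha$. Let $K$ be its fraction
field, and $E$ the universal connection over $O$.

Every transform $T_\nu E_K$ extends to a connection $T_\nu E$ over $O$, namely
the reflexive extension which agrees with $E$ off $\Sigma$. No partial sum is
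constant on the hyperplane $\lambda_\alpha=c$. So the special fibre is
irreducible, and $T_\nu E$ is an $O$-point of $T_\nu Z$.

Let $\hat E$ be the completion of $E$ at $a$, a free $O[[z]]$-module. Over
$K[[z]]$ it has the basis $e_1,\dots,e_n$ from the proof of lemma \ref{jac}. For
integers $s\equiv s'$ modulo $p$ put
$$
V(s,s')=\hat E[1/z]\cap\bigl(K[[w]]\,z^se_1\oplus K[[w]]\,z^{s'+c}e_2\bigr)\ .
$$
This is a $\theta$-invariant reflexive, hence free, $O[[w]]$-module of rank $2$.
Both eigenvalues of $\theta$ on it are congruent to $\lambda_1+s$ modulo
$(w,\varpi)$. By Hensel's lemma, $\hat E$ is the sum of the generalized
eigenspaces of $\theta$ for its distinct eigenvalues modulo $(w,\varpi)$. These
are modules of rank one belonging to $e_3,\dots,e_n$, together with
\begin{equation}\label{summands}
V(s,s')\ ,\qquad 0\leq s<p\ ,\quad -c\leq s'<p-c\ .
\end{equation}
The same holds for $T_\nu E$, with the two intervals shifted by $\nu_1$ and
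$\nu_2$.

Write $\bar V$ for $V/\varpi V$. If $\vartheta$ is the difference of the two
eigenvalues of $\theta$ on $V(s,s')$, then
$(y_1-y_2)^2=\vartheta^2(\vartheta^{p-1}-1)^2$, and the last factor is a unit.
Thus $\alpha$ is simple if and only if the discriminant of $\theta$ on
$\bar V(s,s')$ has a simple zero at $w=0$.

Multiplication by $z$ identifies $V(s,s')$ with $V(s+1,s'+1)$ and changes
$\theta$ by a scalar. So we may call the integer $j=(s-s')/p$ a \emph{Jordan
level} if $\theta$ is not scalar on $\bar V(s,s')/w\bar V(s,s')$.

\begin{lem}\label{local}
If $0$ and $1$ are Jordan levels, then $\alpha$ is simple. If there is no Jordan
level, then $\alpha$ is split.
\end{lem}

\begin{proof}
The module $\bar V(p,0)$ has colength one in $\bar V(0,0)$. Choose a basis
$v_1,v_2$ of the latter such that $v_1,wv_2$ is a basis of the former. The
off-diagonal entries of $\theta$ then have the form $f_1$ and $wf_2$, and the
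diagonal entries agree modulo $w$. The levels $0$ and $1$ are Jordan exactly
when $f_1(0)\neq0$ and $f_2(0)\neq0$ respectively. The discriminant is
$4wf_1f_2$ modulo $w^2$. This proves the first claim.

Suppose there is no Jordan level. On $V(0,0)/w$, the operator $\theta$ is scalar
modulo $\varpi$ and its eigenvalues differ by $\varpi$. So
$(\theta-\lambda_2-c)/\varpi$ is an idempotent defined over $O$, and $\theta$
can be made diagonal modulo $w$.

Assume that $\theta$ is diagonal modulo $w^j$, $j\geq1$, in a basis $v_1,v_2$ of
$V(0,0)$, numbered like the eigenvalues. Over $K$ the eigenlines have generators
congruent to $v_1,v_2$ modulo $w^j$. Hence
$$
V(pj,0)=\langle w^jv_1,v_2\rangle\ ,\qquad V(0,pj)=\langle v_1,w^jv_2\rangle\ .
$$
As $\pm j$ are not Jordan levels, the coefficients of $w^j$ in both off-diagonal
entries are divisible by $\varpi$. They can therefore be removed by a change of
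basis over $O[[w]]$ which is the identity modulo $w^j$. In the limit $\theta$ is
diagonal over $O[[w]]$, so $y_1,y_2\in O[[w]]$.
\end{proof}

\begin{proof}[Proof of theorem \ref{collide}]
(i) The summands of $T_{-c\alpha}E$ arise from (\ref{summands}) on replacing
$V(s,s')$ by $V(s',s)$. These two modules have the same determinant. Since
$\alpha$ is simple, $\theta$ generates a discrete valuation ring over
$(O/\varpi)[[w]]$, so the $\theta$-invariant lattices in $\bar V(s,s')[1/w]$ are
totally ordered. Hence $\bar V(s,s')=\bar V(s',s)$.

It follows that $E$ and $s_\alpha T_{-c\alpha}E$ have the same special fibre,
including the order of the exponents. Thus $Z$ and $s_\alpha T_{-c\alpha}Z$ meet
at the generic point of the wall, where $G\neq0$. By lemma \ref{walls} (i) they
are equal. Using both values of $c$, we obtain invariance under $T_\alpha$, and
then under $s_\alpha$.

(ii) Suppose $\alpha$ is not split, and let $j$ be a Jordan level. Choose
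$\nu\in L'$ with $\nu_\alpha=j$. The special fibre $E'$ of $T_{p\nu}E$ is a point
of the wall. Its summand for the eigenvalue $\lambda_1$ is
$\bar V(p\nu_1,p\nu_2)$, of level $j$. So the kernel of $\theta-\lambda_1$ on
$E'/z^pE'$ has dimension one. By semicontinuity the same is true at the generic
point of the wall, which says that $0$ is a Jordan level.

The summand of $E'$ for the eigenvalue $\lambda_2$ is
$\bar V(p-c+p\nu_1,-c+p\nu_2)$, of level $\nu_\alpha+1$. The same argument with
$\nu_\alpha=j-1$ therefore shows that $1$ is a Jordan level. By lemma
\ref{local}, $\alpha$ is simple.

(iii) Suppose no root is simple. Fix $a_0\in\Sigma$ and put
$\mu=\epsilon_{a_01}-\epsilon_{a_02}\in\Lambda_0$. Since $\deg G<p$, the
polynomial $G$ does not vanish on the whole preimage of $\mu$ in $\Lambda_1$,
which is a translate of $\F_p^N$. So there is a point $x\in Z$ over $\mu$ at
which $Z\to\Lambda_0$ is smooth. At any $a\neq a_0$ we have
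$$
u_i=-\frac{\partial_w\Phi(0,\mu_i)}{\prod_{j\neq i}(\mu_i-\mu_j)}\ .
$$
The factors of the denominator are distinct primes of the regular local ring of
$x$. By assumption each of them divides the numerator, so $u_i$ is regular at
$x$. The first two coefficients of
$$
\sum_iy_i^2=\sum_i\mu_i^2+2w\sum_i\mu_iu_i+\dots
$$
therefore vanish at $x$. Hence the quadratic differential ${\rm Tr}\,\psi^2$ of
$x$ has no pole outside $a_0$. At $a_0$ it has a double pole with coefficient
$2$. There is no such differential on $\P^1$.
\end{proof}

\section{A complete family of spectral curves}

Let $g$ be the geometric genus of the spectral curve over a geometric generic
point of $P$.

\begin{thm}\label{family}
There is a point $a\in\Sigma$ at which all roots are simple. Moreover $r\geq g$.
\end{thm}

Remove from $\bar P$ the intersections of two distinct divisors $D_\alpha$, the
zeros of the $\mu_\alpha$ on the boundary, and for each simple root the zeros of
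$\partial_w\Phi(0,\mu_i)$ on $D_\alpha$. By lemma \ref{irred} and
(\ref{boundary}), these loci have codimension $\geq2$. By Bertini's theorem the
complement contains an irreducible complete curve through $N$ general points of
$P$. The values of $\mu$ on this curve span $\Lambda_0$. Over its generic point
the spectral curve has geometric genus $g$, and the fibre of $Z\to H(Z)$ has
dimension $e-r$.

Let $\Gamma$ be any smooth connected projective curve, finite over this one,
such that the normalization $\tilde C$ of the spectral curve over $k(\Gamma)$ is
smooth. Let $S$ be the normalization of $\Gamma\times X'$ in the function field
of $\tilde C$, with projections
$$
f:S\to\Gamma\ ,\qquad \pi:S\to X'\ .
$$
For $a\in\Sigma$, the fibre $\pi^{-1}(a)$ is the union of the sections $x_{ai}$
of $f$.

\begin{lem}\label{sections}
If $\epsilon_{ai}-\epsilon_{aj}$ is split, then $x_{ai}$ and $x_{aj}$ are
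disjoint. If all roots at $a$ are simple, then $f$ is smooth along
$\pi^{-1}(a)$.
\end{lem}

\begin{proof}
Let $b\in\Gamma$. If $b$ lies over the boundary, replace $y$ by $y/\mu_\alpha$
for some root $\alpha$. Then $\Phi$ has regular coefficients at $b$ and distinct
roots over $a$. So $S$ is \'etale over $\Gamma\times X'$ above $(b,a)$, unless
$b$ lies over $D_\alpha$ for a root $\alpha$ at $a$. In that case $\alpha$ is
unique up to sign, and only the two corresponding sections can meet over $b$.

If $\alpha$ is split, the coefficients of all $y_i$ are regular at $b$, because
$P$ is normal. Then $\Phi$ is a product of distinct linear factors over the
complete local ring of $(b,a)$, and the normalization $S$ is again \'etale. If
$\alpha$ is simple, $C_b$ is smooth over $a$. The surface $\Phi=0$ is then
smooth over $\Gamma$ at these points, and coincides there with $S$.
\end{proof}

\begin{lem}\label{connected}
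One has $\pi_*\sO_S=\sO_{X'}$.
\end{lem}

\begin{proof}
Let $S\to Y\to X'$ be the Stein factorization. The curve $Y$ is defined over $k$
and is \'etale over $\Sigma$. Take the trace of the tautological section from
$\tilde C$ to $Y_{k(\Gamma)}$. It is a section of the pull-back of
$\omega_{X'}(\Sigma)$. Its value at a point of $Y$ over $a$ is the sum of the
$\mu_{ai}$ for which $x_{ai}$ maps to that point.

The values of $\mu$ on $\Gamma$ span $\Lambda_0$. Applying $k$-linear forms on
$k(\Gamma)$, we therefore get such a section on $Y$ for every
$\mu\in\Lambda_0(k)$. If $Y\neq X'$, take $\mu=\epsilon_{ai}-\epsilon_{aj}$,
where $x_{ai}$ and $x_{aj}$ have different images in $Y$. This gives a nonzero
section of the pull-back of $\omega_{X'}(a)=\sO(-1)$, which is impossible.
\end{proof}

\begin{lem}\label{generate}
If all roots at $a$ are simple, the classes $x_{ai}-x_{aj}$ generate a Zariski
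dense subgroup of the Jacobian of $\tilde C$.
\end{lem}

\begin{proof}
Otherwise there are an abelian variety $A\neq0$ over $k(\Gamma)$ and a map
$\varphi:\tilde C\to A$ whose image generates $A$, with $\varphi(x_{ai})=0$ for
all $i$. Let $\sA$ be the N\'eron model of $A$ over $\Gamma$, and let $\sL$ be
an ample line bundle on a projective completion of $\sA$. By lemma
\ref{sections}, $f$ is smooth on $\pi^{-1}(U)$ for an open neighbourhood $U$ of
$a$. So $\varphi$ extends to $\pi^{-1}(U)\to\sA$.

For $j\geq1$, the degree of $(j\varphi)^*\sL$ on the complete curve
$\pi^{-1}(u)$ does not depend on $u\in U$. For $u=a$ it does not depend on $j$,
since $j\varphi$ maps each $x_{ai}$ to the zero section. Thus, if a geometric
point $\xi$ of $\tilde C$ lies over a point of $U(k)$, the multiples of
$\varphi(\xi)$ have bounded height. So $\varphi(\xi)$ has canonical height zero.

Over the algebraic closure of $k(\Gamma)$, let $A_1\subset A$ be the image of
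the trace of $A$ relative to $k$. By the theorem of Lang and N\'eron (\cite{Co},
section 9), points of canonical height zero are torsion in $A/A_1$. There are
uncountably many $\xi$ and only countably many torsion points. Hence
$\tilde C\to A/A_1$ is constant, and $A=A_1$ is isogenous to an abelian variety
$A_0$ defined over $k$.

Replace $\Gamma$ by a finite cover over which an isogeny $A\to A_0$ is defined.
We obtain a nonconstant morphism $\pi^{-1}(U)\to A_0$ which contracts
$\pi^{-1}(a)$. By constancy of degrees it contracts every fibre of $\pi$. By
lemma \ref{connected} it factors through the rational curve $U$, so it is
constant. This is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{family}]
By theorem \ref{collide} (iii) there is a simple root at some $a$. Join $i$ and
$j$ by an edge if $\epsilon_{ai}-\epsilon_{aj}$ is simple, and let $I$ be a
component of this graph with at least two vertices. Let $i\in I$, $j\notin I$
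and $\beta=\epsilon_{ai}-\epsilon_{aj}$. An edge at $i$ gives a simple root
$\nu$ with $\nu_\beta=1$, and $\nu\in L'$ by theorem \ref{collide} (i). As
$\beta$ is not simple, it is split by (ii). By lemma \ref{sections}, the
sections $x_{ai}$ with $i\in I$ are disjoint from the others. But $\pi^{-1}(a)$
is connected by lemma \ref{connected}, so the graph is connected. By (i) again,
$Z$ is invariant under the whole symmetric group at $a$. This group then acts on
$P$ and preserves $\Phi$. Hence all roots at $a$ are simple.

Let $b$ be the geometric generic point of $\Gamma$, and $E$ a point of $Z$ over
it. Let $J\subset\Pic^0(C_b)$ be the Zariski closure of the group of classes
$\sum\nu_{ai}x_{ai}$, $\nu\in L'$. By lemma \ref{jac} (i), the $J$-orbit of $E$
lies in the fibre of $Z$ over $b$. By lemma \ref{generate}, $J$ maps onto the
Jacobian of $\tilde C$. So by lemma \ref{jac} (ii) the orbit has dimension
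$\geq g$. With theorem \ref{limit} we get $g\leq e-r\leq r$.
\end{proof}

\section{The proof of theorem \ref{periodic}}

We claim that the spectral curve over the geometric generic point of $P$ is
smooth. Take $a=0$ as in theorem \ref{family}, and suppose there is a singular
point over $w_0\in X'(\overline{k(P)})$. Then $w_0\notin\Sigma$. At the generic
point of any prime divisor of $\bar P$, the spectral curve is smooth over $a$,
after rescaling $y$ if the divisor is in the boundary. Indeed, either the roots
over $a$ are distinct, or the divisor is $D_\alpha$ with $\alpha$ simple.

Singular points specialize to singular points. So $w_0$ does not specialize to
$0$ under any extension of the valuation of such a divisor. The minimal
polynomial of $1/w_0$ over $k(P)$ thus has coefficients which are regular on the
normal projective variety $\bar P$. Hence $w_0\in X'(k)$. Lemma \ref{severi} now
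gives $N+r<N+g$, contrary to theorem \ref{family}. This proves the claim.

Thus $g=\gamma$ and $r\geq\gamma$, so $H(Z)=B$. The geometric generic fibre of
$Z\to B\times_{\Lambda_0}\Lambda_1$ is closed and has dimension $e-r\geq\gamma$.
By lemma \ref{jac} (iii) it is the whole fibre of $M_1$. So $Z$ contains every
irreducible subvariety of $M_1$ which dominates $B$.

Now let $Z'$ be any periodic subvariety over $\C$. It contains a minimal one,
$Z''$. Choose $R$ so that the above applies to both $Z$ and $Z''$. Then the
reduction of $Z'$ dominates $B$, and so lies in that of $Z$. As this holds at
all closed points of a dense open subset of ${\rm Spec}\,R$, we have
$Z'\subset Z$ over $\C$, and $Z'=Z$ by minimality. So $M_1$, and with it $M_0$,
has at most one periodic subvariety.

It remains to identify it. Let $\sF$ be the vector space of Fuchsian systems,
and $M^F\subset M_0$ the open set where $E$ is trivial. A general member of
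$\sF$ has residues with distinct eigenvalues and only scalars commuting with all
of them, since $m\geq3$. At such a point the map $(X_a)\mapsto\sum[X_a,A_a]$ is
onto the matrices of trace zero. Hence the exponents can be varied freely in
$\Lambda_0$. Systems with ordered exponents form a finite flat cover of $\sF$,
so every component of $M^F$ dominates $\Lambda_0$. The closure of such a
component is a component of $M_0$. It is periodic, because $L$ permutes the
finitely many components of the generic fibre. Therefore $M^F$ is irreducible
and its closure is the unique periodic subvariety. \qed

\section{The proof of theorems \ref{mainthm} and \ref{dense}}

We are over $\C$ again. Let $(E,\nabla)$ be the Deligne extension of $\rho$ whose
exponents have real part in $[0,1)$. A \emph{marking} is a local frame
$(e_{ai})$ at each $a\in\Sigma$ in which $\nabla=d+J_a\,dz/(z-a)$, where $J_a$ is
constant and upper triangular, and $(J_a)_{ij}=0$ unless
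$(J_a)_{ii}=(J_a)_{jj}$. Consider $\lambda\in\Lambda_0$ with
$\lambda_{ai}=(J_a)_{ii}+\nu_{ai}$ and $\nu_{ai}\in\Z$. We let $E_\lambda$ be the
extension with local frames $(z-a)^{\nu_{ai}}e_{ai}$. It is logarithmic exactly
when
$$
\lambda_{aj}-\lambda_{ai}\geq0\quad\text{whenever}\quad(J_a)_{ij}\neq0\ ,
$$
and then we call $\lambda$ \emph{admissible}. By Levelt's normal form, every
logarithmic connection of degree $0$ with monodromy $\rho$ arises in this way
from some marking \cite{AB}.

A local subsystem $V$ corresponds at $a$ to a $J_a$-invariant subspace of $\C^n$.
The residue theorem for the determinant shows that the subbundle of $E_\lambda$
defined by $V$ has degree
\begin{equation}\label{deg}
-\sum_{a\in\Sigma}\ \max_{I}\ \sum_{i\in I}\Rea\lambda_{ai}\ ,
\end{equation}
where $I$ runs through the nonzero Pl\"ucker coordinates of that subspace. The
connection is semistable if these numbers are $\leq0$ for all proper nonzero
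$V$, and stable if they are $<0$.

Fix a basis of $L$ in order to speak of cubes. For a closed subset
$Y\subset M_0$, count the admissible $\lambda$ in a cube of side $\ell$ for which
$(E_\lambda,\nabla)$ is stable and lies in $Y$. Let $n_Y(\ell)$ be the maximum of
this count over all cubes and all marked representations, and put
$\delta(Y)=\limsup_{\ell\to\infty}n_Y(\ell)/\ell^N$.

\begin{prop}\label{density}
If $\delta(Y)>0$, then $Y\supset M^F$.
\end{prop}

\begin{proof}
We may assume that $Y$ is minimal with $\delta(Y)>0$. Since $\delta$ is
subadditive, $Y$ is irreducible. It dominates $\Lambda_0$, because a fixed
hypersurface contains $O(\ell^{N-1})$ points of any cube.

Let $\nu\in L$, and choose an integer $q>1/\delta(Y)$. Take a sequence of sets
counted by $n_Y(\ell)$ which realizes the limit superior. The translates of such
a set by $0,\nu,\dots,(q-1)\nu$ lie in a set of size $\ell^N+O(\ell^{N-1})$. So
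two of them overlap in a positive proportion of the cube. Passing to a
subsequence, we find a fixed $j$ with $0<j<q$ such that $E_\lambda$ and
$E_{\lambda+j\nu}$ both lie in $Y$ for a positive proportion of the $\lambda$.

Discard the $O(\ell^{N-1})$ values of $\lambda$ for which some $\lambda_\alpha$
is an integer of absolute value $\leq|j\nu|$. For the others, all intermediate
exponents in the definition of $T_{j\nu}$ are admissible, and
$E_{\lambda+j\nu}=T_{j\nu}E_\lambda$. Hence
$\delta(Y\cap\overline{T_{j\nu}Y})>0$. By minimality $Y=\overline{T_{j\nu}Y}$.
So $Y$ is periodic, and theorem \ref{periodic} applies.
\end{proof}

\begin{proof}[Proof of theorem \ref{mainthm}]
A connection on the trivial bundle is semistable. If $(E_\lambda,\nabla)$ is
semistable but not stable, some partial sum of $\lambda$ is zero, and this
happens for $O(\ell^{N-1})$ points of a cube. For the stable ones apply
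proposition \ref{density} to $Y=M_0\setminus M^F$.
\end{proof}

\begin{proof}[Proof of theorem \ref{dense}]
If the systems with monodromy $\rho$ are dense, one of them has no vanishing
partial sum. It has no proper invariant subbundle of degree $0$, so it is stable.

Conversely, choose a marking for which some $(E_\lambda,\nabla)$ is stable.
Admissibility says that $\Rea\lambda$ lies in a convex cone with nonempty
interior. By (\ref{deg}), in which only finitely many expressions occur,
stability says that $\Rea\lambda$ lies in an open cone. The two cones meet, so
their intersection contains arbitrarily large cubes.

Let $\sF_\rho\subset\sF$ be the Zariski closure of the systems with monodromy
$\rho$. It is invariant under conjugation and defines a closed subset of $M^F$.
The union $Y$ of this subset with $M_0\setminus M^F$ is closed and contains every
stable $(E_\lambda,\nabla)$. So $\delta(Y)>0$, and proposition \ref{density}
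gives $\sF_\rho=\sF$.
\end{proof}

\section{Some examples}

\noindent
{\bf (8.1)} Let $\rho$ be reducible with a single Jordan block at every point of
$\Sigma$. The argument of \cite{EH}, theorem 1.1, shows that a semistable
$(E_\lambda,\nabla)$ has $\lambda_{a1}=\dots=\lambda_{an}$ for all $a$. Such
$\lambda$ lie in a proper linear subspace. Bolibruch's three-dimensional
counterexamples, where semistable connections exist but the bundle is never
trivial, thus belong to the exceptional set of theorem \ref{mainthm}.

\medskip
For the next two examples, let $\rho_0$ be a representation of
$\pi_1(\P^1\setminus\{0,1,\infty\})$ with Zariski dense image in $GL(2,\C)$, such
that the squares of the local monodromies have distinct eigenvalues. Its
logarithmic extensions $E$ of degree $1$ are indexed by a coset of the lattice of
exponents. Each of them is $\sO(i)\oplus\sO(1-i)$ for some $i$.

\medskip
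\noindent
{\bf (8.2)} Let $f(z)=z^2$ and, up to a change of coordinate,
$\Sigma=\{0,\infty,1,-1\}$. The representation $f^*\rho_0$ is irreducible. For
$a\in\Sigma$, the bundles $(f^*E)(-a)\cong\sO(2i-1)\oplus\sO(1-2i)$ are
logarithmic extensions of degree $0$, and none is trivial. So the exceptional set
in theorem \ref{mainthm} can be infinite for irreducible monodromy.

\medskip
\noindent
{\bf (8.3)} Let $f:X\to\P^1$ be a double cover of any genus $\geq1$ whose branch
points include $0,1,\infty$. Let $\Sigma$ consist of the three points over them,
and let $a\in\Sigma$. Again $f^*\rho_0$ is irreducible. The bundles $(f^*E)(-a)$
have degree $0$ and are not semistable. Their exponents fill a whole coset of
$2L$, which has positive density. So in positive genus the semistable extensions
provided by \cite{EV} need not have density one.

\end{document}
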